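# Independent sets and two-variable integer programs with an excluded planar odd minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every planar graph $H$, Maximum Weight Independent Set can be solved in polynomial time on graphs without $H$ as an odd minor. This proves a conjecture of Fiorini, Kober and McFarland and determines the complexity of the problem on every odd-minor-closed class. We obtain the same dichotomy for quadratic binary optimization on minor-closed classes of signed graphs, and for integer programs with two entries $\pm1$ per row.

## 1. Introduction

A *signed graph* is a loopless graph, possibly with parallel edges, with signs $\sigma(e)\in\{\pm1\}$. The sign of a walk is the product of its edge signs, and the graph is *balanced* if it has no negative cycle. *Switching* at a vertex reverses the signs of its edges. A *minor* is obtained by deletions, switchings and contractions of positive edges. An unsigned graph $H$ is an *odd minor* of $G$ if it is a minor when all edges of both graphs are made negative.

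Consider the integer program

$$\max\{w^Tx: Ax\le b,\ l\le x\le u,\ x\in\mathbb Z^n\},\tag{IP}$$

with integer data, possibly infinite bounds, and two nonzero entries in each row of $A$. Its signed graph has a vertex for each column and an edge for each row. An edge is negative if the two entries of its row have the same sign. Maximum Weight Independent Set (MWIS) is a special case in which all edges are negative.

Choi, Gorsky, Kim, McFarland and Wiederrecht [2] and McFarland [16] ask for the largest classes on which these problems are tractable. MWIS is NP-hard on planar graphs [8], so a tractable class must omit a planar graph unless P = NP. The main question of [2] is which planar odd minors suffice. Fiorini, Kober and McFarland [7] conjecture that all of them do.

### Previous results

MWIS was known to be polynomial on the following classes, each of which excludes a planar odd minor.

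- Graphs with no odd $K_4$ minor (Gerards [10]).
- Graphs with boundedly many disjoint odd cycles (Fiorini, Joret, Weltge and Yuditsky [6], following [1, 3]). This is the core of their algorithm for totally $\Delta$-modular programs with two nonzeros per row.
- Graphs of bounded OCP-treewidth [2]. These exclude both of two particular planar graphs, a parity handle and a parity vortex.
- Graphs given with an embedding of bounded genus that has boundedly many vertex-disjoint odd faces [7].

McFarland [16] extended the result of [2] to programs with bounded domains and large coefficients, provided that a rooted grid is also excluded.

### New results

**Theorem 1.** For every planar signed graph $H$ there is a deterministic polynomial-time algorithm that, given a signed graph $G$ with no $H$ minor and rationals $b_v$ and $J_e\ge0$, minimizes

$$F(x)=\sum_{v\in V(G)} b_vx_v-\sum_{e=uv\in E(G)}\sigma(e)J_e\,x_ux_v\tag{1}$$

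over $x\in\{\pm1\}^{V(G)}$.

Up to a constant, every quadratic function of binary variables has the form (1). The degree of the polynomial running time depends on $H$. No embedding or decomposition is needed as input.

**Theorem 2.** Let $\mathcal C$ be an odd-minor-closed class of graphs. MWIS on $\mathcal C$ is solvable in polynomial time if $\mathcal C$ omits a planar graph, and is NP-hard otherwise.

**Theorem 3.** Let $\mathcal C$ be a minor-closed class of signed graphs. Restrict (IP) to matrices with entries in $\{0,\pm1\}$ and signed graph in $\mathcal C$. This problem is solvable in polynomial time if $\mathcal C$ omits a planar signed graph, and is NP-hard otherwise. The same holds for minimizing (1).

Following [16], call a column a *root* if it has an entry outside $\{0,\pm1\}$. Let $\mathcal W_k$ be the positive $k\times k$ grid rooted at its first row.

**Corollary 4.** Fix $k$ and a planar signed graph $H$. If the signed graph of $A$ has no $H$ minor and no rooted $\mathcal W_k$ minor, then (IP) can be solved in time polynomial in the input size and $\|u-l\|_\infty$.

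Thus any one planar signed graph can replace the two parity obstructions in McFarland's algorithmic theorem.

### Method

We reduce Theorem 1 to a problem on a triangulated surface. There may be unboundedly many unbalanced parts, but they cannot be spread over a large grid (Sections 5 and 6). At each stage of a recursion, they can therefore be covered by already solved patches whose boundaries lie near a few centres (Section 3). Outside the patches, a solution is a family of curves. The patches and the unknown optimal curves form a graph of bounded treewidth, which makes dynamic programming possible (Section 4).

Describing independent sets by dual walks with homology constraints comes from [3, 7, 18]. A dynamic program over curves between bipartite vortices appears in [6]. Our normalization is a form of the persistency theorems of [12, 19]. Dvořák [4] used Theorem C below in a similar way, to confine vertices of large degree.

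## 2. Preliminaries

"Bounded" means bounded in terms of the fixed parameters. A *penalty* is a cost large enough to enforce a constraint. We compute optimal values; solutions are recovered by fixing variables one at a time. Subroutines return exact optima of subproblems, so bit sizes remain polynomial.

### 2.1 A recursion lemma

Let $Z\subseteq V(G)$. A component of $G-Y$ is *heavy* if it contains more than $\frac23|Z|$ vertices of $Z$. There is at most one such component. A vertex set $D$ is *$r$-light* if

$$|N(D)|\le r\quad\text{and}\quad |D\cap Z|\le\tfrac23|Z|+r.$$

An *objective* on $G$ has a variable with a bounded domain at each vertex. It is a sum of terms, each having a clique of at most three vertices as its scope. A *restriction* is obtained by deleting terms and substituting constants for some variables. The graph and the scopes stay unchanged. The *table* of $D$ gives, for each assignment on $N(D)$, the minimum over $x_D$ of the sum of the terms whose scopes meet $D$.

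**Lemma 5.** Fix $r$ and a family of objectives. Suppose that for each objective $F$ in the family, each restriction $F'$ and each $Z$ of size $\kappa=6r+1$, we can compute $\min F'$ in polynomial time, given an oracle for the $F'$-tables of $r$-light sets. Then we can compute $\min F$ in polynomial time.

*Proof.* There are polynomially many connected sets $C$ with $|N(C)|<\kappa$, and they include the components of $G$. We compute their $F$-tables in order of size.

If $|C\cup N(C)|\le\kappa$, use enumeration. Otherwise choose $Z$ of size $\kappa$ with $N(C)\subseteq Z\subseteq C\cup N(C)$. For each assignment on $Z$, form $F'$ by keeping the terms that meet $C$ and substituting the assignment. The values $\min F'$ determine the table of $C$.

It remains to implement the oracle. Let $D$ be $r$-light. The only variables of $D$ on which $F'$ can depend lie in $(D\cap C)\setminus Z$. Each component $C'$ of this set has $N(C')\subseteq N(D)\cup(D\cap Z)$, so

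$$|N(C')|\le 2r+\tfrac23\kappa<\kappa.$$

Also $C'\subsetneq C$, because $Z$ meets $C$. The tables of these components are therefore known. Adding them, and the remaining terms that meet $D$, gives the required table. ∎

### 2.2 Results from graph minor theory

An *$a$-near-embedding* is a drawing with crossings in a closed surface of Euler genus at most $a$, together with closed discs called *cells*, satisfying the following conditions.

- The cells have disjoint interiors and meet one another only in vertices. Their boundaries meet the drawing only in vertices, and each edge lies in one cell. Vertices not interior to a cell are called *nodes*.
- At most $a$ cells, called *vortices*, have more than three nodes.
- If a vortex has nodes $v_1,\dots,v_m$ in cyclic order, the graph drawn in it has a path decomposition $X_1,\dots,X_m$ with $v_i\in X_i$ and $|X_i\cap X_{i+1}|\le a$.

**Theorem A (local structure theorem).** For every $q$ there are $a$, $\theta_0\ge\max(q,3a+3)$ and a polynomial-time algorithm as follows. Its input is a graph $G$ and a set $Z$ such that $G-Y$ has a heavy component whenever $|Y|\le\theta_0$. It returns one of:

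1. a $K_q$ minor model such that, whenever $|Y|<q$, every branch set disjoint from $Y$ lies in the heavy component of $G-Y$;
2. a set $A$ of at most $a$ vertices and an $a$-near-embedding of $G-A$ such that, whenever $Y\supseteq A$ and $|Y|\le3a+3$, the heavy component of $G-Y$ contains a node.

This is the Robertson–Seymour theorem in the form of [14, Theorem 2.11]; see also [11] for the algorithm. It is applied to a large wall whose tangle is a truncation of the tangle of $Z$, found as in [22, Section 4.2]. The bound $a$ does not depend on the size of the wall. The conditions on $Y$ express that the tangle controls the model, or that the near-embedding is central. The path decompositions come from [20, (8.1)].

**Theorem B** ([9, Theorem 13]). For every $\ell$ there is $q>8\ell$ as follows. Suppose $G$ has a $K_q$ model but no odd $K_\ell$ minor. Then there is a set $X$ with $|X|<8\ell$ such that a bipartite block of $G-X$ meets all branch sets disjoint from $X$.

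We also use that graphs of bounded genus and bounded radius have bounded treewidth [5], and that Euler genus is additive over blocks [17].

## 3. Covering marked vertices of a triangulation

A *triangulation* $T$ is the graph of a simplicial triangulation of a closed connected surface. It is 3-connected. "Triangle" always means a face. For $R\subseteq V(T)$, an *$R$-grid of order $k$* is a minor model of the $k\times k$ grid in which every branch set meets $R$. Write $B(X,\rho)$ for the set of vertices within distance $\rho$ of $X$.

We recall some notions from [21]. A *tangle* of order $\theta$ chooses a small side of each separation of order less than $\theta$, so that no three small sides cover the graph and no small side contains all vertices. It is *respectful* if every simple closed curve that meets $T$ only in vertices, fewer than $\theta$ of them, bounds a disc whose contents form a small side. This disc is the curve's *inside*. A set $S$ is *free* if it is not contained in a small side of order less than $|S|$.

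The *radial graph* is the embedded vertex–face incidence graph. Two triangles are *close* if they are equal, or if there is a closed radial walk of length less than $2\theta$ such that each of them lies on the walk or inside a cycle of the walk. Otherwise they are *far*; that is, their distance in the tangle metric is $\theta$.

**Theorem C** ([21, XII, (3.2)]; see also [4]). For every surface and every $N$, the following holds for all sufficiently large $\theta$. Let $T$ triangulate the surface and have a respectful tangle of order $\theta$. Let $t_1,\dots,t_N$ be pairwise far triangles with free vertex sets. Inside each $t_i$, take a closed disc that meets $T$ exactly in the three corners. Consider any forest drawn in the surface that meets these discs exactly in their corners. Then $T$ contains a forest that induces the same partition of the $3N$ corners into components.

**Lemma 6.** For all $g,k$ there is $\rho\ge2$ as follows. Let $T$ be a triangulation of Euler genus at most $g$ with no $R$-grid of order $k$, and let $Z\subseteq V(T)$. Then there is a nonempty set $X$ of at most $\rho$ vertices such that:

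> for every $v\in R$ there is $Y\subseteq B(X,\rho)$ with $|Y|\le\rho$ for which $v$ lies in no heavy component of $T-Y$.

*Proof.* We use induction on $g$, for all $k$ at once. Fix a cubic planar graph $L$ with a $k\times k$ grid minor, and put $N=|V(L)|$. Choose $\theta\ge4$ that satisfies Theorem C for all surfaces of Euler genus at most $g$.

If some $Y$ of size at most $3\theta$ leaves no heavy component, take $X$ to be $Y$ together with any vertex. So assume that each such $Y$ leaves a heavy component $D(Y)$.

For each separation of order less than $\theta$, call the side that avoids the heavy component small. This defines a tangle, because $D(Y_1\cup Y_2\cup Y_3)$ is contained in each $D(Y_i)$.

**Case 1: some cycle $Q$ of length less than $\theta$ bounds no disc disjoint from $D=D(V(Q))$.**

This cannot occur on the sphere. Cut along $Q$, keep the part containing $D$, and cap each boundary cycle with a cone. The resulting triangulation $T'$ has smaller Euler genus: either $Q$ is nonseparating, or the discarded part is not a disc.

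Call the cone vertices and the copies of vertices of $Q$ *new*. There are at most $2\theta+2$ new vertices, and deleting them leaves a subgraph of $T$. Hence $T'$ has no $(R\cap D)$-grid of order $(2\theta+3)k$.

Apply induction to $T'$, $R\cap D$ and $Z\cap D$. In each resulting set $X'$ or $Y'$, remove the new vertices and add $V(Q)$, obtaining $X$ or $Y$. The distance bound persists, since a path from $Y'$ to $X'$ can be stopped at its first new vertex. A heavy component of $T-Y$ lies in $D$, and therefore in a heavy component of $T'-Y'$. Thus $Y$ serves the same vertex as $Y'$. For $v\in R\setminus D$, take $Y=V(Q)$.

**Case 2: there is no such cycle.**

Then the tangle is respectful. Indeed, a simple closed curve meeting $T$ in at most two vertices bounds a disc with no interior vertex. One meeting $T$ in three or more vertices is isotopic, with all vertices fixed, to the cycle through those vertices.

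The vertex set of each triangle is free, by 3-connectivity. Choose a maximal family of pairwise far triangles that meet $R$. These triangles are vertex-disjoint.

The family has fewer than $N$ members. Otherwise draw $L$ in the surface with the discs of Theorem C as its vertices, and its edges as disjoint arcs between corners. Theorem C gives corresponding disjoint paths in $T$. Together with the triangles they form a model of $L$ whose branch sets all meet $R$. This gives an $R$-grid of order $k$, a contradiction.

For each triangle $t$ in the family, let $\mathcal Y_t$ consist of the connected sets $Y$ with $|Y|\le3\theta$ and $D(Y)\cap t=\varnothing$. It contains $V(t)$. Choose $Y_t\in\mathcal Y_t$ with $|D(Y_t)|$ minimum. Let $X$ be the union of the sets $Y_t$, or any single vertex if $R$ is empty.

Let $v\in R$. A triangle containing $v$ is close to some $t$ in the family. Let $Y$ consist of the vertices of the triangles on the witnessing walk, or let $Y=V(t)$ if the two triangles are equal. Then $Y\in\mathcal Y_t$ and $v\notin D(Y)$. There are three possibilities.

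- If $Y$ meets $Y_t$, then $Y\subseteq B(X,3\theta)$, so $Y$ serves $v$.
- If $Y$ avoids $D(Y_t)$, then $D(Y_t)\subseteq D(Y)$, so $Y_t$ serves $v$.
- Otherwise $Y\subseteq D(Y_t)$. The graph $T-D(Y_t)$ is connected, avoids $Y$ and contains $t$, so it avoids $D(Y)$. Thus $D(Y)\subseteq D(Y_t)\setminus Y$, contradicting the choice of $Y_t$. ∎

## 4. Optimization on a surface

Let $T$ be a signed triangulation, with an objective $\sum_t f_t$ that has one term per triangle. A triangle $t$ is *soft* if:

- its variables have domain $\{\pm1\}$;
- there is $s_t\in\{\pm1\}^t$ with $\sigma(uv)=s_t(u)s_t(v)$ on its three edges;
- $f_t$ is submodular in the switched variables $s_t(v)x_v$.

**Theorem 7.** Fix $g$, $k$ and a bound on the domain sizes. Suppose we are given $T$ of Euler genus at most $g$ and a set $R$ such that $T$ has no $R$-grid of order $k$ and every triangle disjoint from $R$ is soft. Then the objective can be minimized in polynomial time.

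Take $\rho$ from Lemma 6 and put $r=\rho^2$. Restrictions preserve softness. By Lemma 5, we may assume that we are given a set $Z$ and an oracle for the tables of $r$-light sets.

### 4.1 Patches

Find $X$ as in Lemma 6 by enumeration, and put $B=B(X,\rho)$. Let $U_0$ be the set of triangles meeting $B$. For a set $P$ of triangles, let $\partial P$ be the set of edges with exactly one side in $P$.

Start with the following polynomially many sets of triangles:

- the singletons $\{t\}$ with $t\in U_0$;
- for each $Y\subseteq B$ with $|Y|\le\rho$ and each non-heavy component $D$ of $T-Y$, the set of triangles meeting $D$.

Their union $U$ contains all triangles meeting $R$. Boundary edges of a set of the second kind have both ends in $Y$. Thus every set has at most $r$ boundary edges, each lying on a triangle of $U_0$.

Cuts in the dual graph satisfy

$$|\partial(P\setminus P')|+|\partial(P'\setminus P)|\le|\partial P|+|\partial P'|.$$

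So if two of our sets intersect, we can remove the intersection from one of them without increasing its boundary size. Its new boundary lies in $\partial P\cup\partial P'$. Repeat until the sets are disjoint, and then split them into their connected components in the dual graph. Call the resulting sets *patches*.

The patches partition $U$, and each has at most $r$ boundary edges. Each contains, or shares an edge with, a triangle of $U_0$. The triangles meeting a single ball $B(\{x\},\rho)$ are connected in the dual graph. Hence **$U$ has at most $\rho$ components in the dual graph.**

Let $\operatorname{int}P$ be the set of vertices all of whose triangles lie in the patch $P$. Let $\operatorname{bd}P$ be the set of its other vertices, so that $|\operatorname{bd}P|\le|\partial P|\le r$. The set $\operatorname{int}P$ is empty or lies in one of the sets $D\cup Y$ above. It is therefore $r$-light, and the oracle gives us

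$$\tau_P(x_{\operatorname{bd}P})=\min_{x_{\operatorname{int}P}}\sum_{t\in P}f_t(x).$$

Call the triangles outside $U$ *ordinary*. They are soft. It remains to minimize

$$\sum_P\tau_P+\sum_{t\text{ ordinary}}f_t.\tag{2}$$

### 4.2 Normalization

For each ordinary $t$, subtract a constant so that $f_t(s_t)+f_t(-s_t)=0$. For $h\in\mathbb R^t$, define

$$\hat f_t(h)=\frac12\int_{-\Lambda}^{\Lambda} f_t\big(\operatorname{sign}(h-\lambda s_t)\big)\,d\lambda,\qquad \Lambda>\|h\|_\infty.$$

This does not depend on $\Lambda$. In switched coordinates it is a rescaled Lovász extension [15]. It is convex, and linear on each of the six cones given by an ordering of the numbers $s_t(v)h_v$. It has the following properties.

- **(L1)** It agrees with $f_t$ on $\{\pm1\}^t$, and $\hat f_t(h+\lambda s_t)=\hat f_t(h)+\lambda f_t(s_t)$.
- **(L2)** It is the maximum of six linear forms, and hence is subadditive.
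- **(L3)** If $\alpha,\beta$ are odd nondecreasing real functions, applied coordinatewise, then $\hat f_t(\alpha(h)+\beta(h))=\hat f_t(\alpha(h))+\hat f_t(\beta(h))$.

Property (L3) holds because such functions preserve each of the six cones.

**Lemma 8.** In polynomial time, and changing the minimum of (2) only by a known constant, we can arrange that $\hat f_t\ge0$ and $f_t(\pm s_t)=0$ for every ordinary $t$.

*Proof.* Let $W$ be the set of vertices lying in no patch, and let $\hat F=\sum\hat f_t$, summed over the ordinary triangles. By linear programming, minimize $\hat F(h)$ over vectors supported on $W$ with $\|h\|_\infty\le1$.

Suppose the minimum is negative. Decompose a minimizer according to the level sets of $|h|$. By (L3), one of the resulting $\{0,\pm1\}$-vectors is also a minimizer; call it $h$.

Given an assignment $x$, let $x'$ be obtained by overwriting $x$ with $h$ on the support of $h$. Let $h'$ equal $h$ where $h$ and $x$ agree, and zero elsewhere. On the ordinary triangles, clipping $x+2h$ to $[-1,1]$ gives $x'$, with remainder $2h'$. By (L3), (L2) and the minimality of $h$,

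$$\hat F(x')+2\hat F(h')=\hat F(x+2h)\le\hat F(x)+2\hat F(h)\le\hat F(x)+2\hat F(h').$$

So $x'$ costs no more than $x$. Substitute the values of $h$ on its support, adjust the constants, and repeat. Each round eliminates a variable on which some term depended, so there are at most $|W|$ rounds.

Now $\hat F\ge0$ on all vectors supported on $W$. By (L2) and linear programming duality, we can find linear forms $\pi_t\le\hat f_t$ whose sum has zero coefficients on $W$. Replace each $f_t$ by $f_t-\pi_t$. The sum $\sum\pi_t$ involves only boundary vertices of patches, so it can be absorbed into the functions $\tau_P$. The new extensions are nonnegative. Their values at $\pm s_t$ sum to zero, so both are zero. ∎

From now on we assume this normalization. By (L1), $\hat f_t$ is invariant under adding multiples of $s_t$. By (L3) and nonnegativity,

$$f_t(\operatorname{sign}h)\le\hat f_t(h)\quad\text{whenever all entries of $h$ are odd integers.}\tag{3}$$

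### 4.3 Curves and configurations

Let $n$ be the number of triangles. Order the ends of each edge $e=uv$, and put $\delta_e(h)=h_u-\sigma(e)h_v$. We say that $h$ *breaks* $e$ if $\delta_e(h)\ne0$.

A *step* is a pair $(t,y)$, where $t$ is ordinary and $y\in\{\pm1\}^t\setminus\{\pm s_t\}$. It breaks exactly two edges of $t$, and its cost is $f_t(y)$. A *curve* is a sequence

$$e_0,(t_1,y_1),e_1,\dots,(t_j,y_j),e_j$$

with the following properties. The edges $e_{i-1},e_i$ are the two edges broken by the $i$th step. For $0<i<j$, the triangles $t_i,t_{i+1}$ are the two sides of $e_i$, and $y_i,y_{i+1}$ agree on its ends. The curve is *closed* if $e_0=e_j$ and these conditions hold cyclically. Repetitions are allowed.

A *port* is an edge between a patch and an ordinary triangle. A *configuration* consists of:

1. An assignment $x^P$ on $\operatorname{bd}P$ for each patch, such that patches sharing an edge agree on its ends. A port is *active* if the assignment of its patch breaks it.
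2. A multiset of curves with at most $n$ steps in total. Each curve is closed or links two distinct active ports, and in the latter case it agrees with the patch assignments on those ports. Every active port is an end of exactly one curve.

The cost of a configuration is $\sum_P\tau_P(x^P)$ plus the cost of all its steps.

Not every configuration comes from an assignment. The obstruction is measured by a bounded number of integers, which we now define.

By a search from $U$ in the dual graph, give each ordinary triangle a parent across a *parent edge*, so that following parents leads to $U$. Let $Q$ be the set of edges that have an ordinary side and are not parent edges.

The cycle space of $Q$ over $\mathbb F_2$ has dimension at most $g+\rho$. To see this, map it to the first homology group of the surface, which has dimension at most $g$. An element of the kernel is the boundary of a union of components of the dual graph with $Q$ removed. There are at most $\rho$ such components. We can therefore choose $Q_0\subseteq Q$ with $|Q_0|\le g+\rho$ such that $Q\setminus Q_0$ is a forest.

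Given a configuration, define vectors $h_t$ as follows. If $t$ lies in a patch $P$, let $h_t$ be $x^P$ on $t\cap\operatorname{bd}P$. If $t$ is ordinary, let $\bar y_t$ be the sum of the vectors $y$ over all steps in $t$, and put

$$h_t=\bar y_t+\lambda_ts_t,$$

where $\lambda_t$ is chosen so that $h_t$ agrees with its parent's vector at the first end of the parent edge. For $e\in Q_0$, let $\Phi_e$ be the difference between the vectors on its two sides, taken in a fixed order, at the first end of $e$.

The vector $\Phi\in\mathbb Z^{Q_0}$ is a fixed linear function of the patch assignments and the step vectors. Thus each patch assignment and each step makes an additive contribution to $\Phi$. For any part of a configuration, the recursion gives $\|h_t\|_\infty\le2n+1$ on ordinary triangles. So the total contribution of any part has entries of absolute value at most $4n+2$.

An assignment $x$ in (2) has a *canonical configuration*. Take its restrictions to the patches, and the step $(t,x|_t)$ for every ordinary $t$ with $x|_t\ne\pm s_t$. These steps form disjoint paths and cycles in the dual graph, which are the curves. The cost equals that of $x$. By induction along parents, every $h_t$ is a restriction of $x$, so $\Phi=0$.

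**Lemma 9.** Every configuration with $\Phi=0$ yields an assignment of no greater cost.

*Proof.* Let $e$ have sides $t,t'$, at least one of them ordinary. We claim that $\delta_e(h_t)=\delta_e(h_{t'})$. Steps that do not break $e$ contribute zero, and so do multiples of $s_t$. If both sides are ordinary, the curves pair the remaining steps on the two sides, and paired steps agree on $e$. If $e$ is a port, the claim follows from condition 2.

So $h_t$ and $h_{t'}$ agree at both ends of $e$ or at neither. Call $e$ *bad* in the second case. Parent edges and edges of $Q_0$ are not bad, so the bad edges form a forest.

If there is a bad edge, some vertex $v$ is incident with exactly one. Walk around $v$ across all its other edges. The value at $v$ never changes, by condition 1 for edges with both sides in $U$. Hence the two sides of the bad edge agree at $v$, a contradiction.

It follows that all the $h_t$ are restrictions of one vector $h$. On an ordinary triangle, the three entries of $h$ are integers of the same parity. They are odd, by induction along parents. Replace $h$ by its sign on the ordinary triangles. This keeps the patch assignments, and by (3) and subadditivity,

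$$f_t(\operatorname{sign}h_t)\le\hat f_t(h_t)=\hat f_t(\bar y_t)\le\sum_{\text{steps }(t,y)}f_t(y).\qquad∎$$

### 4.4 The dynamic program

Consider the canonical configuration of an optimal assignment. Define a multigraph $I$ whose vertices are the patches. It has an edge for each edge of $T$ shared by two patches, and an edge for each curve linking two ports. Its maximum degree is at most $r$.

**The treewidth of $I$ is bounded.** Add each $b\in B$ as a vertex adjacent to the patches containing it. The resulting graph has Euler genus at most $g$, because it is a minor of the dual graph with a vertex inserted in each face. Here we use that the patches are connected and that the curves are disjoint.

Adjacent vertices of $B$ lie in a common patch, and every patch is within distance two of $B$ in the new graph. So every vertex is within distance $2\rho+2$ of $X$. Adding one more vertex adjacent to $X$ gives radius at most $2\rho+3$ and Euler genus at most $g+2\rho$. By [5], the treewidth is at most some $w=w(g,\rho)$.

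Consequently, the patches can be merged two sets at a time, starting from singletons, so that at most $r(w+1)$ edges of $I$ leave each set formed. To see this, take a binary tree decomposition, assign each patch to its own leaf whose bag contains it, and merge along the tree. An edge leaving a merged set has an end in the bag at the top of the corresponding subtree. Put $\omega=2r(w+1)$.

The algorithm does not know $I$. It considers all *states* consisting of:

- a set $\mathcal P$ of patches that shares at most $\omega$ edges with the other patches;
- at most $\omega$ *open* ports of these patches;
- the values that these patches give to the ends of the shared edges and open ports;
- a number of steps, at most $n$;
- a total contribution to $\Phi$, with entries of absolute value at most $4n+2$.

Since $U$ has at most $\rho$ components, $\mathcal P$ is determined by the shared edges and one bit per component. So there are polynomially many states.

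Compute the cheapest way to obtain each state by the following operations, adding costs, step counts and contributions.

1. Take one patch with an assignment, and declare its active ports open.
2. Unite two states with disjoint patch sets whose values agree on their common edges.
3. Add a curve that links two open ports and agrees with their values, and close these ports.
4. Add a closed curve.

The cheapest curve with prescribed end edges, end steps, length and contribution can be found in polynomial time, by extending curves one step at a time. Operations 2–4 increase the number of patches plus the number of steps. Hence the whole computation takes polynomial time.

Return the least cost of a state that has all patches, no open ports and $\Phi=0$. Any way of obtaining such a state gives a configuration, so by Lemma 9 the returned value is at least the optimum.

Conversely, follow the merging order above, and add each linking curve of the optimal configuration as soon as both its ports are present. There are never more than $\omega$ open ports. Add the closed curves last. This attains the optimum and proves Theorem 7. ∎

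## 5. Forcing every planar signed minor

Distances $\|p-p'\|$ between grid positions are taken in the maximum norm.

**Lemma 10.** For all $g,a$ and $m\ge3$ there is $k$ as follows. Let $T$ be connected, of Euler genus at most $g$, and have an $R$-grid of order $k$. Let $O$ be a set of at most $a$ vertices. Then $T-O$ has an $R$-grid $(V_p:p\in[m]^2)$ such that, for each $p$ off the perimeter, every neighbour of $V_p$ in $T$ lies in some $V_{p'}$ with $\|p-p'\|\le1$.

*Proof.* Extend the branch sets to a partition of $V(T)$ and contract them. For large $k$, we can choose $3g+1$ subgrids of order $m$ that avoid the outer perimeter and the image of $O$, and are pairwise at distance at least two.

A *jump* of a subgrid is an edge from one of its non-perimeter vertices to a position at distance at least two. A subgrid with no jump is as required. So suppose each has a jump, and fix one for each.

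A digraph of outdegree at most one is 3-colourable. Hence there are $g+1$ subgrids such that the chosen jump of none ends in another of them. Contract the rest of the grid, which is connected, to a vertex $z$.

Each of these subgrids, together with its perimeter edges to $z$, is a 3-connected planar graph. The ends of its jump lie on no common face, so adding the jump makes it nonplanar. We obtain $g+1$ nonplanar graphs sharing only $z$, contradicting the additivity of Euler genus. ∎

**Lemma 11.** Let $c,j\ge1$ and $m=20c(j+1)$. Let $M$ be a 2-connected signed graph with connected subgraphs $M_p$, $p\in[m]^2$, such that:

- **(a)** $M_p$ meets $M_{p'}$ whenever $p,p'$ are adjacent in the grid;
- **(b)** $M_p$ and $M_{p'}$ are disjoint whenever $\|p-p'\|>c$;
- **(c)** if $p$ is at distance at least $c$ from the perimeter, every edge with an end in $M_p$ belongs to some $M_{p'}$;
- **(d)** every $M_p$ contains a negative cycle.

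Then $\bigcup_pM_p$ contains every signing of the $j\times j$ grid as a minor.

*Proof.* For a set $S$ of positions, write $M[S]=\bigcup_{p\in S}M_p$. By (a), this is connected if $S$ is connected in the grid.

Place each vertex $u\in[j]^2$ of the target grid at position $20cu$. Let $S_u$ be the cross centred there with four arms of length $6c$. The graphs $M[S_u]$ are disjoint by (b). In each, switch to make a spanning tree positive, and contract it to a vertex called $u$.

For a target edge $uv$, let $p_0$ be its midpoint, and let $S_{uv}$ be the box of radius $4c$ around $p_0$. The graphs $M[S_{uv}]$ are pairwise disjoint, and $M[S_{uv}]$ meets $M[S_w]$ exactly when $w\in\{u,v\}$. Let $M'$ be its image after contraction. It suffices to find $u$–$v$ paths of both signs in $M'$.

Let $C$ be a negative cycle in $M_{p_0}$; it avoids the contracted sets. Two disjoint paths from $\{u,v\}$ to $C$, together with the two arcs of $C$, give both signs. If there are no such paths, Menger's theorem gives a vertex $z$ that meets all paths from $\{u,v\}$ to $C$ in $M'$.

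The straight segment of positions from $p_0$ to $S_u$ gives such a path avoiding $v$. The opposite segment gives one avoiding $u$. Both contain $z$. Hence $z$ is an uncontracted vertex, and by (b) it lies in some $M_p$ with $\|p-p_0\|\le c$. Put

$$S=\{p:2c<\|p-p_0\|\le4c\}.$$

The graph $M[S]$ is connected, avoids $z$ and meets $M[S_u]$.

Since $M$ is 2-connected, $M-z$ has a path from $C-z$ to $M[S_u]$. Follow this path, using (c) to place its successive edges in $M_{p_1},M_{p_2},\dots$. By (b), consecutive positions differ by at most $c$, and eventually $\|p_i-p_0\|>2c$. When this first happens, the path has stayed in $M[S_{uv}]$ and has reached $M[S]$. Continue within $M[S]$ to $M[S_u]$. This gives a path from $C$ to $u$ in $M'-z$, a contradiction. ∎

Every planar signed graph is a minor of some signed grid: take a model of its underlying graph in a grid, make the branch sets positive, and give the model edges the required signs.

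## 6. Proof of Theorem 1

By enlarging $H$, we may assume that it is simple and has minimum degree at least three. Merge parallel edges of $G$ that have the same sign. Replace each positive edge by a path of two negative edges, using

$$-Jx_ux_v=J+\min_{z=\pm1}(Jx_uz+Jzx_v).$$

This creates no $H$ minor, since a vertex of degree two cannot be a whole branch set. Now $G$ is simple and all its edges are negative. It has no odd $K_\ell$ minor for $\ell=|V(H)|+|E(H)|$.

Take $q$ from Theorem B, and then $a$ and $\theta_0$ from Theorem A. Apply Lemma 5 with $r=\theta_0$. Restrictions of (1) again have the form (1), up to a constant. So we may assume that we have a set $Z$ and an oracle for the tables of $r$-light sets.

If some $Y$ of size at most $\theta_0$ leaves no heavy component, enumerate the assignments on $Y$ and use the tables of the components of $G-Y$. Otherwise apply Theorem A.

Suppose it returns a clique model. Find a set $X$ and a bipartite block $G_0$ as in Theorem B by enumeration. A component $D$ of $G-X-V(G_0)$ has at most one neighbour in $G_0$, so $Y=X\cup N(D)$ has fewer than $q$ vertices. Some branch set avoids $Y$. It meets $G_0$ and lies in the heavy component of $G-Y$, so $D$ is not heavy and its table is available. Once the values on $X$ are fixed, these tables are unary. The remaining quadratic function on $G_0$ is submodular after switching, and is minimized by a minimum cut.

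We may therefore assume that we have a near-embedding of $G-A$. Enumerate the assignments on $A$ and fix one. We reduce the remaining problem to Theorem 7.

### 6.1 Pieces

A *piece* $\beta$ is a connected signed graph $G_\beta$ with two or three nodes as its *terminals*, together with a cost function $\phi_\beta$ of the terminals. Distinct pieces are edge-disjoint and meet only in terminals.

**Cells that are not vortices.** Each edge between two nodes is a piece. Delete the nodes from the graph in the cell, and group the resulting components by their sets of neighbouring nodes. These components are $r$-light by Theorem A, so their tables are available. A group with two or three neighbouring nodes, together with its edges to them, forms a piece. Its cost is the sum of the tables. Every other group contributes a unary or constant term and is deleted.

**Vortices.** For a vortex with nodes $v_i$ and bags $X_i$, put

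$$S_i=\{v_i\}\cup(X_i\cap X_{i-1})\cup(X_i\cap X_{i+1}),$$

where $X_0=X_{m+1}=\varnothing$. The components of $X_i\setminus S_i$ contain no nodes and have all their neighbours in $A\cup S_i$. So their tables are available too.

Replace the contents of the vortex by new nodes $z_1,\dots,z_m,o$ and positive edges $z_iv_i$, $z_iz_{i+1}$ and $z_io$. Each new edge is a piece, called *virtual*. The domain of $o$ is a singleton, and the domain of $z_i$ is $\{\pm1\}^{S_i}$. Penalties on $z_iv_i$ and $z_iz_{i+1}$ enforce agreement on common vertices. Charge the tables of the components of $X_i\setminus S_i$ to $z_i$. Charge each remaining term of the vortex to one $z_i$ for which $S_i$ contains its scope. This preserves the minimum.

The objective now consists of piece costs and unary costs on nodes. The pieces have two properties.

- **(P1)** Any two terminals are joined within the piece by a path containing no other terminal.
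- **(P2)** For a nonvirtual piece, $\phi_\beta$ is obtained, up to a constant, from a function of the form (1) on $G_\beta$ by minimizing over the nonterminals.

### 6.2 Reduction to one block

Let $\Pi$ be the graph on the nodes in which the terminals of each piece form a clique. Each piece belongs to one block of $\Pi$. A leaf block can be replaced by a unary cost at its cut vertex, by solving the block for each value of that vertex. So it suffices to solve one block with arbitrary unary costs. Blocks with at most three nodes are solved by enumeration. From now on, $\Pi$ is 2-connected and has at least four nodes.

If a node is a terminal of only one piece, then that piece has three terminals. Declare the node a nonterminal and minimize it out, together with its unary cost. This preserves (P1), (P2) and the 2-connectivity of $\Pi$. By repeating this, we either reach three nodes or may assume that every node is a terminal of at least two pieces.

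Let $\hat G$ be the union of the pieces. We claim that no vertex $z$ of $\hat G$ separates two other nodes. If $z$ is a node, this follows from (P1) and the connectivity of $\Pi-z$.

If $z$ is a nonterminal of $\beta$, it suffices to show that the other pieces connect all the nodes. Each component of their union contains a terminal of $\beta$. If there were several components, one would contain exactly one terminal $u$ of $\beta$. It would also contain another node, since $u$ belongs to a second piece. Then $u$ would be a cut vertex of $\Pi$. This proves the claim.

Hence all nodes lie in one 2-connected block $M$ of $\hat G$. Put $M_\beta=M\cap G_\beta$. The paths in (P1) lie in $M$, and every vertex of $M_\beta$ has a path to a terminal within $M_\beta$. So $M_\beta$ is connected.

Call $\beta$ *tame* if it is nonvirtual and $M_\beta$ is balanced. **For a tame piece, $\phi_\beta$ is submodular after a switching that makes $M_\beta$ positive.** Indeed, each component of $G_\beta-V(M)$ has just one neighbour in $M$, so minimizing over it gives a unary term. The remaining function is submodular after switching, and partial minimization preserves submodularity.

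### 6.3 The triangulation

Build a simple signed graph $\Gamma$ as follows. Keep the nodes. For each piece $\beta$ and each terminal $u$, add a copy $u_\beta$ with the same domain. Join it to $u$ by a positive edge carrying a penalty for disagreement. Make the copies belonging to $\beta$ a clique, and place $\phi_\beta$ on it. Give the edge $u_\beta v_\beta$ the sign of a fixed $u$–$v$ path from (P1).

Each cell contains at most one piece with three terminals, and the vortex replacements are planar. So $\Gamma$ embeds in the surface, with the triangle of each three-terminal piece bounding a face. Since $\Gamma$ is connected, we may replace every face by discs along its boundary walks without increasing the Euler genus.

In every other face, with boundary walk $v_1,\dots,v_d$, insert a new cycle $w_1\dots w_d$ and a new vertex adjacent to all the $w_i$. Join $w_i$ to $v_i$ and $v_{i+1}$. The result is a triangulation $T$ of Euler genus at most $a$.

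If the boundary walk is positive, choose signs $s_i$ with $s_is_{i+1}=\sigma(v_iv_{i+1})$ cyclically. Give $w_iv_i$ the sign $s_i$ and $w_iv_{i+1}$ the sign $s_{i+1}$, and make the other new edges positive. Then all new triangles in this face are balanced. If the walk is negative, sign the new edges arbitrarily.

Assign every cost term to a triangle containing its scope. Let $R$ consist of:

- the nodes introduced for vortices;
- the copies belonging to pieces that are not tame;
- the vertices inserted in negative faces.

Every triangle disjoint from $R$ is balanced and has Boolean variables. It carries only unary costs, agreement penalties on positive edges, and costs of tame pieces. So it is soft.

### 6.4 There is no large $R$-grid

Give each vertex of $T$ a *shadow* in $M$. The shadow of a node is that node. The shadow of $u_\beta$ is $M_\beta$. The shadow of a vertex inserted in a face is the union of the graphs $M_\beta$ over all pieces with a copy on that face.

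Shadows are connected, and the shadows of adjacent vertices intersect. Every vertex of $T$ is within distance five of every node in its shadow. Two intersecting shadows share a node, so their vertices are within distance ten in $T$.

Let $O$ be the set of vortex nodes $o$ in $\Pi$, so that $|O|\le a$. If $\Pi$ contains a virtual edge, then by 2-connectivity it contains the whole corresponding fan $o,z_1,\dots,z_m$. Thus the ends of every virtual edge are within distance six of $O$ in $T$.

Consider a vertex at distance more than eleven from $O$. Its shadow has no virtual edge and is a subgraph of $G$. If the vertex belongs to $R$, its shadow also contains a negative cycle. For a copy, this holds because $M_\beta$ is unbalanced. For a vertex in a negative face, replace the clique edges of the boundary walk by their chosen paths. This gives a negative closed walk in the shadow, and hence a negative cycle.

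Choose $j$ such that $H$ is a minor of a signed $j\times j$ grid. Take $k$ from Lemma 10 with $g=a$ and $m=200(j+1)+24$. Suppose that $T$ has an $R$-grid of order $k$, and let $(V_p)$ be the grid given by that lemma.

Keep the central array of side $200(j+1)$. A path of length $d\le11$ that starts in a central $V_p$ ends in some $V_{p'}$ with $\|p-p'\|\le d$. In particular, the central sets are at distance more than eleven from $O$.

For central $p$, let $M_p$ be the union of the shadows of the vertices of $V_p$. These graphs are connected. By the preceding paragraphs they satisfy (a), (b) and (d) of Lemma 11 with $c=10$. For (c), an edge with an end in $M_p$ lies in some $M_\beta$, which is the shadow of a copy within distance ten of $V_p$.

By Lemma 11, $\bigcup_p M_p\subseteq G$ contains $H$ as a minor, a contradiction. So $T$ has no $R$-grid of order $k$, and Theorem 7 applies. This proves Theorem 1. ∎

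## 7. Proofs of the consequences

**Proof of Theorem 2.** For a sufficiently large penalty $L$, MWIS is equivalent to minimizing

$$-\sum_v w_v\frac{1+x_v}{2}+L\sum_{uv\in E(G)}(1+x_u)(1+x_v).$$

Up to a constant, this has the form (1) with all edges negative. If $\mathcal C$ omits a planar graph $H$, then no member of $\mathcal C$ has $H$ as an odd minor, and Theorem 1 applies. Otherwise $\mathcal C$ contains all planar graphs, and the problem is NP-hard [8]. ∎

**Proof of Theorem 3.** Both hardness statements follow from planar MWIS, and the algorithm for (1) is Theorem 1. For (IP) we use a proximity argument as in [6, Section 3], which we include for completeness.

If the linear relaxation is infeasible, we are done. If it is unbounded, it suffices to decide integer feasibility, so we set $w=0$. We may thus compute an optimal solution $x^*$ of the relaxation, and we may take it to be half-integral [13].

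Let $z$ be any feasible integer point. Define $z'_i=x_i^*$ if $x_i^*$ is an integer, and $z'_i=x_i^*+\frac12\operatorname{sign}(z_i-x_i^*)$ otherwise.

A constraint that is not tight at $x^*$ holds at $z'$, since its left side changes by at most one and becomes an integer. In a tight constraint, the variables are all integral at $x^*$ or all nonintegral. On these variables, each of $z'-x^*$ and $z-z'$ is obtained from $z-x^*$ by an odd nondecreasing function. Such functions preserve inequalities of the forms $\pm d_i\pm d_j\le0$ and $\pm d_i\le0$.

Hence $z'$ is feasible, and $z-z'$ is a feasible direction at $x^*$. By the optimality of $x^*$, we have $w^Tz\le w^Tz'$.

We may therefore fix the integral coordinates of $x^*$, and write the others as $x_i^*+y_i/2$ with $y_i=\pm1$. The only remaining constraints are the tight rows on two nonintegral variables. Such a row, with coefficients $a_i,a_j$, is enforced by the penalty $L(1+a_iy_i)(1+a_jy_j)$. The sign of its edge is $-a_ia_j$. We obtain an instance of (1) on a subgraph of the signed graph of $A$, and Theorem 1 applies. ∎

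**Proof of Corollary 4.** By the results collected in [16, Sections 2.3 and 3], excluding $\mathcal W_k$ lets us compute a tree decomposition of the following kind. Every bag has bounded size, apart from nonroot vertices that occur only in a single leaf bag.

Run the standard dynamic program over assignments to the bounded parts of the bags, as in [16, Section 6]. Once such an assignment is fixed at a leaf, the remaining program has coefficients in $\{0,\pm1\}$ and an $H$-minor-free signed graph. Theorem 3 solves it. ∎

## References

1. S. Artmann, R. Weismantel, R. Zenklusen. A strongly polynomial algorithm for bimodular integer linear programming. STOC 2017.
2. M. Choi, M. Gorsky, G. Kim, C. McFarland, S. Wiederrecht. Odd-Cycle-Packing-treewidth: On the Maximum Independent Set problem in odd-minor-free graph classes. arXiv:2511.10019.
3. M. Conforti, S. Fiorini, T. Huynh, G. Joret, S. Weltge. The stable set problem in graphs with bounded genus and bounded odd cycle packing number. SODA 2020.
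4. Z. Dvořák. A stronger structure theorem for excluded topological minors. arXiv:1209.0129.
5. D. Eppstein. Diameter and treewidth in minor-closed graph families. *Algorithmica* 27 (2000).
6. S. Fiorini, G. Joret, S. Weltge, Y. Yuditsky. Integer programs with bounded subdeterminants and two nonzeros per row. *J. ACM* 72 (2025).
7. S. Fiorini, S. Kober, C. McFarland. Odd faces as a parameter for maximum independent set in embedded graphs. arXiv:2611.21256; to appear in SODA 2027.
8. M. Garey, D. Johnson. The rectilinear Steiner tree problem is NP-complete. *SIAM J. Appl. Math.* 32 (1977).
9. J. Geelen, B. Gerards, B. Reed, P. Seymour, A. Vetta. On the odd-minor variant of Hadwiger's conjecture. *J. Combin. Theory B* 99 (2009).
10. A. Gerards. A min-max relation for stable sets in graphs with no odd-$K_4$. *J. Combin. Theory B* 47 (1989).
11. M. Gorsky, M. Seweryn, S. Wiederrecht. Polynomial bounds for the Graph Minor Structure Theorem. arXiv:2504.02532.
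12. P. Hammer, P. Hansen, B. Simeone. Roof duality, complementation and persistency in quadratic 0–1 optimization. *Math. Programming* 28 (1984).
13. D. Hochbaum, N. Megiddo, J. Naor, A. Tamir. Tight bounds and 2-approximation algorithms for integer programs with two variables per inequality. *Math. Programming* 62 (1993).
14. K. Kawarabayashi, R. Thomas, P. Wollan. Quickly excluding a non-planar graph. arXiv:2010.12397.
15. L. Lovász. Submodular functions and convexity. In *Mathematical Programming: The State of the Art*, Springer, 1983.
16. C. McFarland. Totally Δ-modular tree decompositions of graphic matrices for integer programming. arXiv:2602.01499.
17. B. Mohar, C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.
18. S. Morell, I. Seidel, S. Weltge. Minimum-cost integer circulations in given homology classes. SODA 2021.
19. G. Nemhauser, L. Trotter. Vertex packings: structural properties and algorithms. *Math. Programming* 8 (1975).
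20. N. Robertson, P. Seymour. Graph Minors IX. Disjoint crossed paths. *J. Combin. Theory B* 49 (1990).
21. N. Robertson, P. Seymour. Graph Minors XI. Circuits on a surface; XII. Distance on a surface. *J. Combin. Theory B* 60 (1994); 64 (1995).
22. D. Thilikos, S. Wiederrecht. Excluding surfaces as minors in graphs. arXiv:2601.19230.
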